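\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\divider}[1]{\medskip\noindent$\bullet\quad${\bf #1}\par\smallskip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Blow-up for Maxwell-Klein-Gordon]{Finite time blow-up for the Maxwell-Klein-Gordon equation with a smooth external current in all supercritical dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every dimension $n\ge5$ the Maxwell-Klein-Gordon equations, driven by a smooth, compactly supported, conserved external current, can develop a singularity from smooth compactly supported data. This is the entire energy-supercritical range. The singularity is not self-similar. It is a cascade of converging real free waves, each of which is radiated by an instability of the zero set of the earlier ones. In five dimensions the cascade sustains itself because an explicit gain factor, $2/\sqrt\pi$, exceeds one.
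\end{abstract}

\maketitle

\section{Introduction}

We work on Minkowski space $\R^{1+n}$ with signature $(-,+,\dots,+)$, so that $\Box=-\partial_t^2+\Delta$. The unknowns are a complex scalar field $\phi$ and a real one-form $A$, with covariant derivative $D_\alpha:=\partial_\alpha+iA_\alpha$ and curvature $F_{\alpha\beta}:=\partial_\alpha A_\beta-\partial_\beta A_\alpha$. An \emph{external current} is a given real one-form $\Jc$ with $\partial^\alpha\Jc_\alpha=0$. The \emph{Maxwell-Klein-Gordon equations} with external current $\Jc$ are
\begin{equation}\label{mkg}
\partial^\beta F_{\alpha\beta}=\operatorname{Im}(\phi\overline{D_\alpha\phi})+\Jc_\alpha,\qquad D^\alpha D_\alpha\phi=0.
\end{equation}
They are gauge invariant, and covariant under Poincar\'e transformations and under the scaling in which $\phi$ and $A_\alpha$ have the dimensions of $length^{-1}$. The energy is subcritical for $n\le3$, critical for $n=4$, and supercritical for $n\ge5$.

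We recall what is known when $\Jc=0$. For $n=3$, global regularity is due to Eardley and Moncrief \cite{em}, and global well-posedness in the energy space to Klainerman and Machedon \cite{km}. Rodnianski and Tao \cite{rt} proved global regularity for $n\ge6$ when the critical Sobolev norm is small. Krieger, Sterbenz and Tataru \cite{kst} reached $n=4$ for small energy, and the smallness was then removed by Oh and Tataru \cite{ot} and by Krieger and L\"uhrmann \cite{kl}. It was suggested in \cite{rt} that large data global regularity should fail for $n>4$. We prove this in every such dimension, when a smooth external current is allowed. We write $\phi[t]$ for $(\phi(t),\partial_t\phi(t))$.

\begin{theorem}\label{main}
Let $n\ge5$, $l\ge0$ and $\delta>0$. There exist real $\phi_0,\phi_1\in C_c^\infty(\R^n)$, and an external current $\Jc\in C_c^\infty((0,\infty)\times\R^n)$ with $\|\Jc\|_{C^l}\le\delta$, such that \eqref{mkg} with data $\phi[0]=(\phi_0,\phi_1)$, $A[0]=0$ has no smooth solution on $[0,2]\times\R^n$. More precisely, there is a smooth solution in the cone $\{0\le t<2,\ |x|\le2-t\}$, unique up to gauge, and
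$$\limsup_{t\to2}\ (2-t)\sup_{|x|\le2-t}|\phi(t,x)|=\infty.$$
\end{theorem}

The current is smooth through the singular time, and the scalar equation is not forced. The data are large, and depend on $l$ and $\delta$.

We know of no published blow-up result for \eqref{mkg}. For the Yang-Mills equations in five dimensions there is self-similar blow-up \cite{cst}, but this uses the non-abelian structure. The system \eqref{mkg} is closer to a defocusing cubic wave equation. Blow-up for defocusing supercritical equations was found in \cite{tao}, \cite{mrrs}, \cite{swz}, \cite{cip}, for specially designed nonlinearities or well inside the supercritical range; for instance \cite{cip} treats the real cubic wave equation for $n\ge9$. Our general plan is borrowed from the layered constructions of C\'ordoba and Mart\'inez-Zoroa \cite{cmz} in fluid mechanics (see also \cite{abc}): a smooth force plants a very small seed, which the earlier layers amplify exponentially. The idea of a configuration which builds a smaller copy of itself appears in \cite{tao-ns}.

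The mechanism is as follows. Every real free wave $\phi$, with $A=0$, solves the unforced equations. Near a timelike piece of its zero set, a large wave of this kind looks like the linear function $\phi=X$, which is exponentially unstable. This is a version of the instability of the sphaleron of the $1+1$ dimensional abelian Higgs model \cite{bs}. We start the instability with a tiny current, so that it has a small but fixed size when it leaves the backward light cone of the intended singularity. It then radiates a new real wave, of much shorter wavelength, which runs along the cone to the tip.

The strength of such a wave is its \emph{slope} $r^2\partial_t\phi$ on the cone. This quantity is scale invariant, and when $n=5$ it is not increased by focusing. One weak instability produces only a small multiple of the slope which drove it. We shall see, however, that a long sequence of them, ordered from the shortest wavelength to the longest, produces a multiple close to $-2/\sqrt\pi=-1.128\ldots$. The zero sets needed to repeat the process are supplied by earlier waves arriving from the opposite direction.

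We do not remove the current. It is used only to plant the seeds and to erase a residue of comparable size. But the free waves have further timelike zero sets inside the cone, whose instabilities are far stronger than these errors are small, so that one cannot simply solve backwards from the singularity. It would be very interesting to decide whether the unforced equation blows up for $n=5$.

\section{Notation}\label{notation-sec}

Except at the end of Section \ref{iteration-sec}, we take $n=5$. We write $x=r\omega$ with $\omega\in S^4$, and work in the solid cone $\Cone:=\{t+r\le0\}$. The vector field $L:=\partial_t-\partial_r$ is tangent to the generators of $\partial\Cone$. Past and future are meant in the causal sense. If $(t',r'\omega')$ is in the future of $(t,r\omega)$, then $t'+r'\ge t+r$ and
\begin{equation}\label{causal}
rr'|\omega-\omega'|^2\le(t'-t)^2-(r'-r)^2\le2(t'-t)(t'+r'-t-r).
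\end{equation}
We use $\nabla$ for the spacetime gradient and $|\cdot|$ for Euclidean norms. For a two-form $G$ we put $(\dv G)_\alpha:=\partial^\beta G_{\alpha\beta}$; this is always a conserved current.

Each step of the construction has a large parameter $N$, and we set
$$h:=N^{-1/2},\qquad\Gamma:=(\log N)^{5/2}.$$
The constants $C,c>0$, and those implicit in $\lesssim$ and $O(\cdot)$, may change from line to line. They may depend on the parameters fixed in Section \ref{iteration-sec}, but not on $N$ or on the step. We write $f=\OO_h(B)$ if
$$|\nabla^lf|\le B\,\Gamma^{C(l+1)}h^{-l}(l!)^2\qquad\text{for all }l\ge0,$$
and $f=\OO(B)$ if this holds with $1$ in place of $h$. Here $B$ may be a function which varies by a bounded factor over distances $h$ (respectively $1$). The Cartan-Gorny interpolation inequality $\|f^{(l)}\|_\infty\le C^l\|f\|_\infty^{1/2}(\|f^{(2l)}\|_\infty+(2l)!\|f\|_\infty)^{1/2}$ on $[0,1]$, see \cite{gorny}, applied along past directed segments and followed by polarization, shows that
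\begin{equation}\label{interp}
f=\OO_h(B)\ \text{ and }\ |f|\le N^{-c}B\quad\Longrightarrow\quad f=\OO_h(N^{-c/2}B).
\end{equation}
All smooth cutoffs and mollifiers are in the Gevrey class $2$. We fix one such function $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

Write $\phi=u+iw$. We use the gauge $\partial^\alpha A_\alpha=-uw$, which is of the type introduced by 't~Hooft \cite{th}. It leads to the reduced system
\begin{equation}\label{reduced}
\begin{split}
\Box u&=2A^\alpha\partial_\alpha w+u(A^\alpha A_\alpha-w^2),\\
\Box w&=u^2w-2A^\alpha\partial_\alpha u+A^\alpha A_\alpha w,\\
\Box A_\alpha&=u^2A_\alpha-2w\partial_\alpha u+w^2A_\alpha-\Jc_\alpha.
\end{split}
\end{equation}
With $y:=(w,A)$ we abbreviate the last two equations as
\begin{equation}\label{caricature}
\Box y=u^2y+\MM(\nabla u)y+y^3-\Jc,
\end{equation}
where the matrix $\MM$ is linear in its argument. For a solution of \eqref{reduced}, put $\mathsf g:=\partial^\alpha A_\alpha+uw$. The two equations in \eqref{mkg} then hold up to the errors $\partial_\alpha\mathsf g$ and $i\mathsf g\phi$, and taking a divergence gives $\Box\mathsf g=|\phi|^2\mathsf g$. Hence a solution of \eqref{reduced} with $y=0$ in the past solves \eqref{mkg}.

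\section{Converging waves}

A \emph{profile} is a continuous real function $Q(v,\omega)$ on $(-\infty,0]\times S^4$ with $|\partial_v^lQ|\le C^{l+1}l!\,e^{cv}$ for all $l$. We measure its variation in $\omega$ with the norm $\sup_{v\le0,\,l\le2}e^{-cv}|\partial_v^l\,\cdot\,|$, and write $\partial_v^{-1}Q$ for the primitive which vanishes at $-\infty$. To a profile we associate the real free wave
$$W[Q](t,x):=\frac1{4\pi^2}\int_{S^4}\partial_vQ(t+x\cdot\omega',\omega')\,d\omega'\qquad\text{on }\Cone.$$

\begin{lemma}\label{laplace}
We have $|\nabla^lW[Q]|\le C^{l+1}l!\,e^{c(t+r)}\langle t\rangle^{-2}$. If $1\le r\le N$, and $Q$ varies by at most $\delta$ on $\{|\omega'-\omega|\le\Gamma r^{-1/2}\}$, then at $(t,r\omega)\in\Cone$
\begin{align*}
r^2W[Q]&=\partial_v^{-1}Q(t+r,\omega)+O(\delta+r^{-1/2}),\\
r^2\,dW[Q]&=Q(t+r,\omega)\,d(t+r)+O(\delta+r^{-1/2}).
\end{align*}
\end{lemma}

\begin{proof}
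We have $t+x\cdot\omega'=t+r-\frac r2|\omega-\omega'|^2$ and $\int e^{-cr|\omega-\omega'|^2}d\omega'\lesssim\langle r\rangle^{-2}$. This gives the first claim, and reduces the others to the case where $Q$ is independent of $\omega'$. In that case, with $P=\partial_v^{-1}Q$, two integrations by parts give
$$W[Q]=\frac12\int_{-1}^1P''(t+rs)(1-s^2)\,ds=\frac{P(t+r)+P(t-r)}{r^2}-\frac1{r^3}\int_{t-r}^{t+r}P.\qedhere$$
\end{proof}

\section{The transfer map}\label{transfer-sec}

We now consider solutions of \eqref{reduced} with $\Jc=0$ which depend only on time $T$ and one space variable $X$. We use the coordinates $V:=T-X$ and $X$, in which $\Box=\partial_X^2-2\partial_X\partial_V$. At $u=X$ the matrix $\MM_0:=\MM(dX)$ is symmetric. It acts by $\mp2$ on $w\pm A_X$, and by $0$ on the other Cartesian components of $A$. Since $-\partial_X^2+X^2-2$ has the eigenvalue $-1$, the linearized equations have the growing solution $y^0$ given by
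$$w=e^V\varphi(X),\qquad A=e^V\varphi(X)\,dX,\qquad\varphi(X):=e^{X-X^2/2}.$$

We need to know what this mode radiates, and how it affects a much finer wave which passes through it. Given exponents $\kappa_0=1$ and $\kappa_1,\dots,\kappa_J\ge\Lambda/2$, put $z_j:=e^{\kappa_jV}$. For a power series $q=\sum_{m\ne0}q_mz^m$ in these variables we set $\|q\|:=\sum2^{|m|}|q_m|$.

\begin{proposition}[Planar solutions]\label{planar}
Let $K\ge1$, and let $\Lambda$ be large and $\eps$ small depending only on $K$. Let $q$ be a series in $z_1,\dots,z_J$ with $\|q\|\le K$. Then there is a series $\TT_\eps q$ in $z_0,\dots,z_J$ with the following properties.

{\rm(a)} Put $f:=\partial_V^{-1}q$ and $f^+:=\partial_V^{-1}\TT_\eps q$. There is a solution $(u,y)=(X+f+p,\,y)$ of \eqref{reduced} on $\{V\le0\}$ such that the $l$-th derivatives of
$$y-\eps y^0,\qquad p\ \ (\text{for }X\le0),\qquad p-(f^+-f)\ \ (\text{for }X\ge0)$$
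are bounded by $C^{l+1}l!\,e^{2V-c|X|}$, locally uniformly in $\kappa$.

{\rm(b)} With $o(1)\to0$ as $\Lambda\to\infty$, and uniformly in $J$,
\begin{equation}\label{transfer}
\big\|\TT_\eps q-q-\eps^2z_0^2\,(e\sqrt\pi-e\pi\,q)\big\|\le C_K|\eps|^4+o(1)|\eps|^2.
\end{equation}

{\rm(c)} The sequence of coefficients of $\TT_\eps q$ is even in $\eps$, holomorphic in $(\eps,q)$, real for real $(\eps,q)$, and jointly real analytic in $(\eps,q,\kappa)$. The terms containing only $z_0$ form the series $\TT_\eps0$, which is a convergent power series in $(\eps z_0)^2$ with first term $e\sqrt\pi(\eps z_0)^2$.
\end{proposition}

We prove this in Section \ref{planar-sec}. Formula \eqref{transfer} pushes $q|_{V=0}$ towards $1/\sqrt\pi$, whereas the background $X=\frac12(T+X)-\frac12V$ has slope $-\frac12$ in $V$. This is the origin of the factor $-2/\sqrt\pi$.

To exploit it we compose $J+1$ transfer maps. Let $(\eps_j,\kappa_j,S_j)_{j=0}^J$ be parameters, where now $\kappa_0>0$ is arbitrary. Define functions of $v\le0$ by
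\begin{equation}\label{recursion}
Q_{J+1}:=0,\qquad Q_j:=S_j\,\TT_{\eps_j}(Q_{j+1}/S_j)\quad(j=J,\dots,0),
\end{equation}
where the $j$-th map is applied in the variable $V=\kappa_jv$. Thus $Q_j$ is a series in $e^{\kappa_jv},\dots,e^{\kappa_Jv}$. We call the parameters \emph{$\delta_0$-regular} if
$$\Big|\frac{\kappa_j}{\Lambda^j\kappa_0}-1\Big|\le\delta_0,\qquad\Big|\frac{S_j}{S_0}-1\Big|\le\delta_0,\qquad|\eps_0|\le\delta_0,\qquad|\eps_j|^2\le\frac1J\quad(j\ge1).$$

\begin{proposition}[Gain]\label{gain}
There is an integer $J$ such that for all large $\Lambda$ the following holds for some $0<\delta_0<\frac1{100}$. For $\delta_0$-regular parameters, Proposition \ref{planar} applies with $K=e^{36}$ at each step of \eqref{recursion}. Moreover, if $|Q_*/S_0-0.55|\le\delta_0$, there is $\tau\in(0,1)$, depending smoothly on $\eps_0,\kappa,S,Q_*$, such that $Q_0(0)=Q_*$ when $\eps_1^2=\dots=\eps_J^2=\tau/J$.
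\end{proposition}

\begin{proof}
First let $S_j=1$, $\kappa_j=\Lambda^j$ and $\eps_0=0$. Since $4e\pi<35$, \eqref{transfer} gives $1+\|Q_j\|\le(1+35/J)(1+\|Q_{j+1}\|)$ for $J$ and $\Lambda$ large. So $\|Q_j\|\le e^{35}$. Now take $\eps_j^2=\tau/J$ for $j\ge1$, with $\tau$ complex and $|\tau|\le1$. At $v=0$, \eqref{transfer} is Euler's method for the equation $\dot q=e\sqrt\pi-e\pi q$, and hence
$$Q_0(0)=\pi^{-1/2}(1-e^{-e\pi\tau})+O(1/J)+o(1)$$
uniformly in $\tau$. Since $0.55\sqrt\pi<0.98<1-e^{-e\pi}$, the main term equals $0.55$ at some point of $(0,1)$, and has non-zero derivative there. By Rouch\'e's theorem, for $J$ and $\Lambda$ large the function $Q_0(0)-0.55$ has exactly one zero in a small disc about this point. That zero is simple and real. The general case follows from scaling, continuity and the implicit function theorem.
\end{proof}

\section{The crossing proposition}

The next proposition says that the transfer map describes what happens when a zero set crosses the cone.

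Let $B\subset S^4$ be a ball of radius $\sim1$, let $\rr:B\to[1,\frac32]$ be smooth, and let $\Sigma\subset\partial\Cone$ be the graph $r=\rr(\omega)$. Put $t_-:=-\max\rr-N^{-1/4}$ and $t_+:=-\min\rr+N^{-1/4}$. Let $U$ be a real function such that
\begin{equation}\label{U1}
U=0,\qquad|dU|\lesssim1,\qquad|LU|\sim1,\qquad\sigma^2:=\partial^\alpha U\partial_\alpha U\sim1\qquad\text{on }\Sigma,
\end{equation}
and such that in $\Cone$, within distance $N^{-1/4}$ of $\Sigma$,
\begin{equation}\label{U2}
|\nabla^2U|\le N^{0.22},\qquad\nabla^2U=\OO_h(h^{-1}).
\end{equation}
Then $\rr$ is $O(1)$-Lipschitz. The quantities
\begin{equation}\label{kS}
S:=\frac{r^2\sigma^2}{LU},\qquad\kappa:=\frac{\sigma^{3/2}}{|LU|}=|S|^{3/4}r^{-3/2}|LU|^{-1/4},
\end{equation}
evaluated on $\Sigma$, are $O(N^{0.22})$-Lipschitz functions of $\omega$.

Let $\eps(\omega)$ be a real function and $Q$ a profile, both vanishing within $\Gamma^{-1}$ of the complement of $B$. Assume that for each $\omega\in B$ Proposition \ref{planar} applies, with uniform constants, to $\eps$ and $q=Q/S$ in the variable $V=\kappa v$. Put $Q^+:=S\,\TT_\eps(Q/S)$, and assume that $\eps$, $Q$ and $Q^+$ are $O(N^{0.22})$-Lipschitz in $\omega$.

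\begin{proposition}[Crossing]\label{crossing}
Under these assumptions, let $u^-$ be a real free wave on $\Cone\cap\{t\ge t_-\}$ such that, within distance $N^{-1/4}$ of $\Sigma$,
\begin{equation}\label{in}
u^-=NU+N^{3/2}W[Q](\cdot/h)+\OO_h(N^{1/2-c}).
\end{equation}
If $N$ is large, there is a two-form $G=\OO_h(e^{-\Gamma/2})$, supported within $\Gamma^Ch$ of $\Sigma$, and a smooth solution $(\phi,A)$ of \eqref{mkg} on $\Cone\cap\{t\ge t_-\}$ with $\Jc=\dv G$, with the following properties. Outside the future of the support of $G$ it equals $(u^-,0)$. For $t\ge t_+$ it equals $(u^-+u^+,0)$, where $u^+$ is a real free wave and, for a new $c>0$,
\begin{equation}\label{out}
u^+=N^{3/2}W[Q^+-Q](\cdot/h)+\OO_h\big(N^{1/2-c}(h+|t|)^{-2}\big).
\end{equation}
\end{proposition}

We prove this in Section \ref{crossing-sec}. We first deduce Theorem \ref{main}.

\section{The iteration}\label{iteration-sec}

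We shall construct real free waves $u_0,u_1,\dots$ of wavelengths $\ell_k$ and strengths $N_k$, arriving alternately from the two poles of $S^4$. At time $t\approx-\ell_k$ the wave $u_k$ provides zero sets and $u_{k+1}$ provides slope, and together they produce $u_{k+3}$.

\divider{Choice of constants.}

Take $J$ from Proposition \ref{gain}, and put $M:=4J+5$, $\bar\lambda:=8^{M+1}$ and $\theta:=\sqrt{1.1}$. Fix $\Lambda\ge2\bar\lambda$ and $\delta_0$ as in that proposition. For $0\le j\le J$ put $d_{2j+1}:=\Lambda^{-4j}$ and $d_{2j+2}:=-\Lambda^{-4j}$.

\begin{lemma}\label{descartes}
There is $C_*$ with the following property. Given probability measures $\mu_i$ on $[8^i/2,\,2\cdot8^i]$ for $1\le i\le M$, there are $0<c_i\le C_*$ such that
$$g(\xi):=\sum_{i=1}^M(-1)^ic_i\int e^{-\lambda\xi}\,d\mu_i(\lambda)$$
obeys $g(\nu)=0$ and $g'(\nu)=d_\nu$ for $\nu=1,\dots,2J+2$.
\end{lemma}

\begin{proof}
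A non-trivial combination of the $M$ functions $\int e^{-\lambda\xi}d\mu_i$ has at most as many real zeros, counted with multiplicity, as its coefficients have sign changes. This is Descartes' rule; it follows from Rolle's theorem, because $\partial_\xi+\lambda_*$ removes one sign change if $\lambda_*$ lies in the corresponding gap. Consider the linear map which sends the coefficients to the $M-1$ values and derivatives at the points $\nu$. Every non-zero element of its kernel has non-zero entries of alternating sign. So the kernel is a line, and the map is onto. Take a preimage of the prescribed data, and add a large multiple of a kernel vector. The bounds are uniform by weak compactness of the set of measures.
\end{proof}

Fix $0<\delta_1<\frac14$ so that every such $g$ obeys $|g'-d_\nu|\le\delta_0|d_\nu|/20$ for $|\xi-\nu|\le\delta_1$. Next we take $R$ large, then $\rho$ small, then $c_0>0$ small, and finally $N_0$ large. Put
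$$\gamma:=R\rho^4e^{-\bar\lambda R},\qquad\kappa_*:=2^{3/4}(\gamma R/\theta)^{-1/4},\qquad D:=\frac R{4\kappa_*}.$$
Let $a_k:=\frac1{14}$ if $3$ divides $k$, and $a_k:=\frac3{14}$ otherwise\footnote{The gaps between the scales are unequal in order to stop errors in the slope from accumulating; see the verification of (iv) below.}. Define
$$N_k:=\theta^kN_0,\qquad\ell_0:=1,\qquad\ell_k/\ell_{k-1}:=D^{1/3}N_k^{-a_k},\qquad E_k:=N_k^{-c_0(1+[k])},$$
where $[k]\in\{0,1,2\}$ is the residue of $k$ modulo $3$. Any three consecutive $a_k$ add up to $\frac12$, so
\begin{equation}\label{scales}
\ell_{k+3}/\ell_k=D_kN_{k+1}^{-1/2}\qquad\text{with}\qquad\theta^{-1}D\le D_k\le D.
\end{equation}
Choose signs $\varsigma_k$ with $\varsigma_{k+2}=-\varsigma_k$. Let $\mathcal A_k\subset S^4$ be the ball of radius $10M\rho$ about $(-1)^ke_1$. Fix points $\omega_1,\dots,\omega_M$ within $5M\rho$ of $e_1$ and at least $5\rho$ apart. For $k\ge-2$, let the \emph{cell} $B_{k,i}\subset\mathcal A_k$ be the ball of radius $(1+\frac1{k+3})\rho$ about $(-1)^k\omega_i$.

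\begin{definition}
A real free wave $u_k$ on $\Cone\cap\{t\ge-2\ell_{k-2}\}$ is \emph{$k$-admissible} if $\hat u_k:=N_k^{-1}\ell_k\,u_k(\ell_k\,\cdot)$ has the following properties.
\begin{itemize}
\item[(i)] $|\nabla^l\hat u_k|\le N_k^{(l+1)/1000}(l!)^2\langle t\rangle^{-2}$ for all $l$.
\item[(ii)] $|\nabla^l\hat u_k|\le N_k^{-10}$ for $l\le2$, where $(-1)^kx_1\le0$ and $t\le-N_k^{1/100}$.
\item[(iii)] For $\omega\in\mathcal A_{k+1}$ put $g_\omega(\xi):=\varsigma_k\gamma^{-1}\hat u_k(-r,r\omega)$, where $r=1+\xi/R$. Then for $1\le\nu\le2J+2$ and $|\xi-\nu|\le\delta_1$,
$$|g_\omega(\nu)|\le\tfrac{\delta_1}4|d_\nu|,\qquad|g_\omega'(\xi)-d_\nu|\le\tfrac{\delta_0}{10}|d_\nu|,\qquad|d\hat u_k(-r,r\omega)|\le\gamma^{3/4}.$$
\item[(iv)] On $\partial\Cone$, for $\omega\in B_{k,i}$ and $1\le r\ell_k/\ell_{k-1}\le2$,
$$|r^2\,d\hat u_k-\varsigma_k(-16)^i\,d(t+r)|\le E_k.$$
\end{itemize}
\end{definition}

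Suppose that, for some $k\ge0$, we have a smooth solution of \eqref{mkg} on $\Cone\cap\{t\ge-2\}$ which for $t\ge-2\ell_k$ equals $(u_0+\dots+u_{k+2},0)$, each $u_{k'}$ being $k'$-admissible. We shall modify it for $t\ge-\frac74\ell_k$ so that the same holds with $k+1$ in place of $k$. Rescale so that $\ell_k=1$, put $N:=N_{k+1}$, and write $u_0+\dots+u_{k+2}=NU$.

\divider{The zero sets.}

By (i), and by (ii) for $u_{k+2}$, in the region $\frac12\le|t|\le2$, $\omega\in\mathcal A_{k+1}$ of $\Cone$ we have
\begin{equation}\label{U3}
|\nabla^2U|\le N^{a_{k+1}+0.004}\le N^{0.22},\qquad\nabla^2U=\OO_h(h^{-1}).
\end{equation}
For the second bound we used $\ell_{k+2}\gtrsim N^{-3/7}$. Using also (iv) for $u_{k+1}$, we find on $\partial\Cone$, for $1\le r\le2$ and $\omega\in B_{k+1,i}$, that
\begin{equation}\label{U4}
\begin{split}
U&=\theta^{-1}\hat u_k+O(N^{-1/15}),\\
dU&=\theta^{-1}d\hat u_k+\varsigma_{k+1}(-16)^ir^{-2}d(t+r)+O(E_{k+1}).
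\end{split}
\end{equation}
Note that $L(t+r)=0$ and $\partial^\alpha(t+r)\partial_\alpha=-L$. So by (iii), on each of these generators $U$ has exactly one zero with $|\xi-\nu|<\delta_1$. At this zero $LU=-\varsigma_k\theta^{-1}\gamma R\,d_\nu$ up to a relative error $\delta_0/9$, and
$$S=2\varsigma_{k+3}(-16)^i+O(\gamma^{1/2})+O(E_{k+1}),$$
where the first implicit constant does not depend on $\rho$.

For each cell and each $j$, choose the $\nu\in\{2j+1,2j+2\}$ for which $LU$ has the sign of $S$, so that $\sigma^2>0$. These zeros form a graph $\Sigma_{i,j}$ over $B_{k+1,i}$ which obeys \eqref{U1} and \eqref{U2}. Let $\kappa_j(\omega)$, $S_j(\omega)$ be the quantities \eqref{kS} for this graph. For $R$ large and $\rho$ small, they agree up to a relative error $\delta_0/10$ with the values
\begin{equation}\label{ideal}
\kappa_j=\kappa_*8^i\Lambda^j,\qquad S_j=2\varsigma_{k+3}(-16)^i.
\end{equation}

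\divider{The amplitudes.}

Fix a cell. Since $k\lesssim\log N$, there is a $\Gamma$-Lipschitz function $0\le\zeta\le1$ on $S^4$ which equals $1$ within $\Gamma^{-1}$ of $B_{k+3,i}$, and vanishes within $\Gamma^{-1}$ of the complement of $B_{k+1,i}$. The function $\lambda(\omega):=4\kappa_0(\omega)D_k/R$ takes values in $[8^i/2,\,2\cdot8^i]$. Let $\mu_i$ be the image under $\lambda$ of the probability measure $\zeta^2d\omega/\int\zeta^2$. Having done this for all cells, take $c_i$ and $g$ from Lemma \ref{descartes}. Define $\eps_0(\omega)\ge0$ by
\begin{equation}\label{eps0}
\frac{e\sqrt\pi}{8\pi^2\theta^2}\,\lambda|S_0|e^{-\lambda R}\,\eps_0^2=c_i\,e^{-\bar\lambda R}\,\frac{\rho^4\zeta^2}{\int\zeta^2}.
\end{equation}
Then $\eps_0\le\delta_0$ if $R$ is large. Take $\tau(\omega)$ from Proposition \ref{gain} with $Q_*=1.1\,\varsigma_{k+3}(-16)^i$, and put $\eps_j:=\zeta\sqrt{\tau/J}$ for $j\ge1$.

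These parameters are $\delta_0$-regular and $O(N^{0.22})$-Lipschitz. So \eqref{recursion} defines $O(N^{0.22})$-Lipschitz profiles $Q_j$, supported in the cells, and
\begin{equation}\label{exact}
Q_0(0,\omega)=\theta^2\varsigma_{k+3}(-16)^i\qquad\text{on }B_{k+3,i}.
\end{equation}

\divider{The new wave.}

In each cell we apply Proposition \ref{crossing} to $\Sigma_{i,J},\dots,\Sigma_{i,0}$ in turn. These graphs occur in this order, at times separated by at least $1/(2R)$, and the conclusions \eqref{out} for the earlier graphs add up to the hypothesis \eqref{in} for the next. By \eqref{causal}, the changes made over different cells have disjoint supports for $t\le-\frac12$. After that time they are real free waves. So they can be added together.

We obtain a two-form $G_k=\OO_h(e^{-\Gamma/2})$, and a solution with the additional current $\dv G_k$ which equals $(NU+u_{k+3},0)$ for $t\ge-\frac12$. By \eqref{out} and \eqref{scales},
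\begin{equation}\label{new}
\hat u_{k+3}=\theta^{-2}W[\tilde Q]+\OO(N^{-c}\langle t\rangle^{-2}),\qquad\tilde Q(v,\omega):=Q_0(D_kv,\omega).
\end{equation}
The constant $c$ here does not depend on $c_0$, and we require $4c_0\le\min(c,\frac1{100})$. We now check that $u_{k+3}$ is $(k+3)$-admissible.

Property (i) follows from \eqref{new} and Lemma \ref{laplace}. For (ii), note that a point in the future of the support of $G_k$ obeys $t+x\cdot\omega'\ge-\Gamma^Ch$ for some $\omega'\in\mathcal A_{k+3}$. If also $(-1)^{k+3}x_1\le0$, then $x\cdot\omega'\le|t|/2$, and so $|t|\le2\Gamma^Ch$. Thus $\hat u_{k+3}$ vanishes in the region considered in (ii).

We turn to (iii). For $\omega\in\mathcal A_{k+4}$ and $\omega'\in\mathcal A_{k+3}$, the argument of $\tilde Q$ in $W[\tilde Q](-r,r\omega)$ is $-r(2+O(\rho^2))$. At $v=-2r\le-2$, every monomial in $\tilde Q$ which involves some $\kappa_j$ with $j\ge1$ is at most $e^{-\Lambda R}\le e^{-2\bar\lambda R}$. The other terms are described by Proposition \ref{planar}(c). Hence, by \eqref{eps0},
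$$\partial_v\tilde Q(-2r,\omega')=\tfrac12e\sqrt\pi\,\lambda R\,S_0\eps_0^2\,e^{-\lambda R}e^{-\lambda\xi}+O(Re^{-2\bar\lambda R})$$
in $C^1$ as a function of $\xi\ge0$, with a constant independent of $R$ and $\rho$. We integrate over the cells, whose measure is $O(\rho^4)$, and use \eqref{eps0} again. This gives
$$\|g_\omega-g\|_{C^1([0,2J+3])}\le O(e^{-\bar\lambda R})+O_R(\rho^2)+O_{R,\rho}(N^{-c/2}).$$
Similarly $|d\hat u_{k+3}|\le O_R(\gamma)+O(N^{-c/2})$. By the order in which the constants were chosen, (iii) follows.

For (iv) we apply Lemma \ref{laplace} with $r\sim N^{a_{k+3}}$. By \eqref{exact} and \eqref{new}, the error in (iv) is $O(\delta+N^{-1/28}+\Gamma^CN^{-c})$, where $\delta$ is the variation of the $\kappa_j,S_j$ over angular distances $O(\Gamma N^{-a_{k+3}/2})$. There are two cases. If $[k+1]=0$, then $a_{k+1}=\frac1{14}$ and $a_{k+3}=\frac3{14}$, so \eqref{U3} gives $\delta\le N^{-0.03}$. Otherwise \eqref{U4} and (i) give $\delta\lesssim E_{k+1}+N^{-0.02}$, and $E_{k+1}\lesssim N^{-c_0}E_{k+3}$ because $[k+3]=[k+1]-1$. In both cases the error is at most $E_{k+3}$. This completes the inductive step.

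\divider{Conclusion.}

To start the induction, for $k=-3,-2,-1$ we define $\tilde Q$ as above from the exact values \eqref{ideal}, and put $\hat u_{k+3}:=\theta^{-2}W[\tilde Q]$. The verification just given shows that $u_0,u_1,u_2$ are admissible; (ii) now follows from $t+x\cdot\omega'\le t/2$ and the exponential decay of $\tilde Q$. We start from the solution $(u_0+u_1+u_2,0)$ with no current.

In the limit we obtain a smooth solution on $\Cone\cap\{-2\le t<0\}$ with current $\dv G$, where $G:=\sum_kG_k$. By (iii), \eqref{U4} and \eqref{out}, there are points of $\partial\Cone$ with $|t|\sim\ell_k$ at which $\ell_k|\phi|\gtrsim N_k\to\infty$.

In the original variables, with $\Gamma_k:=(\log N_{k+1})^{5/2}$, we have
$$|\nabla^lG_k|\le C_l\,(N_{k+1}/\ell_k)^{l+2}e^{-\Gamma_k/2},\qquad\log(1/\ell_k)\lesssim k\log N_k\lesssim(\log N_k)^2.$$
So $\sum G_k$ converges in every $C^l$ on the closed cone $\Cone\cap\{t\ge-2\}$, tip included. Each of these norms of $G$ tends to $0$ as $N_0\to\infty$. Also $G=0$ for $t\le-\frac74$. By Stein's extension theorem \cite[Chapter VI]{stein} and a cutoff, $G$ extends to a smooth compactly supported two-form on $\{t>-2\}$ with comparable $C^l$ norms. Put $\Jc:=\dv G$, and extend the data at $t=-2$ to real functions in $C_c^\infty(\R^5)$.

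If $n>5$, we take everything independent of the additional variables, and cut off $G$ and the data outside the cone. Any two smooth solutions with the same data can be put in the Lorenz gauge within the cone, and they then agree by uniqueness for semilinear wave equations. Translating time by $2$ gives Theorem \ref{main}. It remains to prove Propositions \ref{planar} and \ref{crossing}.

\section{Construction of the planar solutions}\label{planar-sec}

On functions $e^{\lambda V}y(X)$ the operator $-\Box+X^2+\mu$ acts as
$$\mathcal L_{\lambda,\mu}:=-\partial_X^2+2\lambda\partial_X+X^2+\mu.$$

\begin{lemma}\label{resolvent}
For $\lambda\ge2$, $-2\le\mu\le2$ and $H\in L^1(\R)$, the equation $\mathcal L_{\lambda,\mu}y=H$ has a unique bounded solution, and uniformly in $\lambda$
$$\lambda\|y\|_\infty+\lambda\|y'\|_1+\|\langle X\rangle^2y\|_1\lesssim\|H\|_1.$$
The solution $g_\lambda$ of $\mathcal L_{\lambda,1}g_\lambda=2\lambda\varphi$ converges boundedly and pointwise to $\int_{-\infty}^X\varphi$ as $\lambda\to\infty$.
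\end{lemma}

\begin{proof}
We have $\mathcal L_{\lambda,\mu}=e^{\lambda X}(-\partial_X^2+X^2+\mu+\lambda^2)e^{-\lambda X}$. A solution of the homogeneous equation either grows or decays like a Gaussian at each end. So a bounded solution decays, and then vanishes by positivity.

Let $\mu=1$, and assume as we may that $H\ge0$ has compact support. The factorization gives a rapidly decaying solution $y\ge0$. Integrating the equation gives $\int\langle X\rangle^2y=\int H$. Also $y'=(2\lambda-\partial_X)^{-1}(H-\langle X\rangle^2y)$, so that $\lambda\|y'\|_1\le\|H\|_1$. This proves the estimate for $\mu=1$. Since
\begin{equation}\label{L1}
\|y\|_1\lesssim\|y\|_\infty^{2/3}\|X^2y\|_1^{1/3},
\end{equation}
the other values of $\mu$ follow by a Neumann series for large $\lambda$. For bounded $\lambda$ they follow from the Fredholm alternative and continuity.

Finally, let $\mathcal G$ be the operator with kernel $\min(1,e^{2\lambda(X-X')})$. Then $g_\lambda=\mathcal G\varphi-\frac1{2\lambda}\mathcal G(\langle X\rangle^2g_\lambda)$. Thus $0\le g_\lambda\le\mathcal G\varphi\lesssim\min(1,e^X)$, and the second term tends to zero at each $X$.
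\end{proof}

\begin{proof}[Proof of Proposition \ref{planar}]
We use series $g=\sum_{m\ne0}g_m(X)z^m$. The derivative $\partial_V$ multiplies $z^m$ by $\lambda_m:=m\cdot\kappa\ge1$. Define
\begin{gather*}
\|g\|_{\mathcal N}:=\sum2^{|m|}\|g_m\|_1,\qquad\|g\|_{\mathcal P}:=\sum2^{|m|}\lambda_m(\|g_m\|_\infty+\|g_m'\|_1),\\
\|g\|_{\mathcal Y}:=\|g\|_{\mathcal P}+\|\langle X\rangle^2g\|_{\mathcal N}.
\end{gather*}
The space $\mathcal P$ is an algebra which acts on $\mathcal N$. We have $\|f\|_{\mathcal P}=\|q\|$ and
\begin{equation}\label{bilinear}
\|y\nabla g\|_{\mathcal N}+\|\langle X\rangle yg\|_{\mathcal N}\lesssim\|y\|_{\mathcal Y}\|g\|_{\mathcal P}.
\end{equation}
Call a series \emph{high} if each of its monomials contains some $z_j$ with $j\ge1$. By \eqref{L1}, if $y$ or $g$ is high then each product in \eqref{bilinear} gains a factor $\Lambda^{-2/3}$. The only exception is $y\,\partial_Vg$ when $y$ is not high.

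\divider{Existence.}

We solve $\Box p=H$ by $p_m:=-\int_{-\infty}^X(2\lambda_m-\partial_X)^{-1}H_m$. This maps $\mathcal N$ to $\mathcal P$, and
\begin{equation}\label{flux}
\partial_Vp\,|_{X=+\infty}=-\frac12\int H\,dX.
\end{equation}
By Lemma \ref{resolvent}, $\mathcal R:=(-\Box+X^2+\MM_0)^{-1}$ maps $\mathcal N$ to $\mathcal Y$ on series with $|m|\ge2$. With $\mathcal K(g):=2Xg+g^2+\MM(\nabla g)$, we have to solve
$$p=\Box^{-1}\big(2A^\alpha\partial_\alpha w+u(A^\alpha A_\alpha-w^2)\big),\qquad y=\eps y^0-\mathcal R\big(\mathcal K(f+p)y+y^3\big).$$
The operator $\mathcal R\mathcal K(f)$ is bounded on $\mathcal Y$, takes values in the high series, and has norm $O_K(\Lambda^{-2/3})$ on those. Hence $1+\mathcal R\mathcal K(f)$ has an inverse of norm $O_K(1)$ when $\Lambda$ is large. By \eqref{bilinear} and the contraction mapping theorem, for small $\eps$ there is a unique small solution. It is holomorphic in $(\eps,q)$, with $y$ odd and $p$ even in $\eps$, and
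$$y=\eps(y^0+y^1)+O_K(|\eps|^3)\quad\text{in }\mathcal Y,\qquad y^1\text{ high},\qquad\|y^1\|_{\mathcal Y}\lesssim_K1.$$
We define $\TT_\eps q:=q+\partial_Vp|_{X=+\infty}$. A small complex change of $\kappa$ changes all the $\lambda_m$ by a small relative amount, and hence changes all the operators above by a small amount in norm. This gives analyticity in $\kappa$. Setting $z_1=\dots=z_J=0$ gives the solution for $q=0$, which by uniqueness depends only on $\eps z_0$. This proves (c), apart from the first coefficient, which is computed next.

\divider{Proof of {\rm(b)}.}

Write $A=a\,dX+b\,dV$, so that $A^\alpha\partial_\alpha=(a-b)\partial_X-a\partial_V$ and $A^\alpha A_\alpha=a^2-2ab$. By \eqref{flux}, the coefficient of $\eps^2$ in $\TT_\eps q$ is
$$\int\Big(a\,\partial_Vw-(a-b)\partial_Xw-\tfrac12(X+f)(a^2-2ab-w^2)\Big)dX,$$
evaluated at $y^0+y^1$. We have $a^0=w^0=z_0\varphi$, $b^0=0$ and $\varphi'=(1-X)\varphi$. So the terms without a high factor contribute
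$$z_0^2\int X\varphi^2\,dX=e\sqrt\pi\,z_0^2.$$
All the other terms are $O_K(\Lambda^{-2/3})$, except for $\int a^0\partial_Vw^1\,dX$. The equation for $w^1$ reads
$$(-\Box+X^2+1)w^1=-2z_0\varphi\,q+O_K(\Lambda^{-2/3})\qquad\text{in }\mathcal N.$$
By Lemma \ref{resolvent}, up to an error $O_K(\Lambda^{-2/3})$,
$$\int a^0\partial_Vw^1\,dX=-z_0^2\sum_mq_mz^m\int\varphi\,g_{\lambda_m+1}\,dX.$$
As $\lambda\to\infty$ we have $\int\varphi g_\lambda\to\frac12(\int\varphi)^2=e\pi$. This proves \eqref{transfer}.

\divider{Proof of {\rm(a)}.}

Replace each of the three norms by $\sum_l\eta^l\|\partial_X^l\,\cdot\,\|/l!$, with $\eta$ a small absolute constant. The product estimates are unchanged, by the Leibniz rule. So is the bound for $\mathcal R$, since the derivatives of the potential $X^2$ map $\mathcal Y$ to $\mathcal N$. Hence $y$ and $p$ are bounded and holomorphic for $|z_j|<2$, $|\operatorname{Im}X|<\eta$.

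For large $|X|$ write \eqref{caricature} as
\begin{equation}\label{elliptic}
y=u^{-2}\big(\Box y-\MM(\nabla u)y-y^3\big),
\end{equation}
where $\partial_V=\sum\kappa_jz_j\partial_{z_j}$. Apply Cauchy's estimates on $\nu$ nested polydiscs, whose radii differ successively by $c/\nu$. Each step gains a factor $C\nu^2/X^2$. Taking $\nu$ to be a small multiple of $|X|$ gives $|y|\lesssim e^{-c|X|}$ for $|z_j|\le\frac32$, $|\operatorname{Im}X|\le\eta/2$. The formula for $\Box^{-1}$ then gives the same decay for $\partial_Xp$, on a slightly smaller domain. Both $y-\eps y^0$ and $p$ vanish to second order at $z=0$, and (a) follows from Cauchy's estimates.
\end{proof}

\section{Interlude: a linear estimate}

We have to follow the instability for a time $\Gamma\gg\log N$, with errors of relative size $N^{-c}$. We therefore need to know that perturbations grow essentially no faster than $y^0$.

Regard a real planar solution $(u,y)$ as a solution on $\{V\le0\}\subset\R^{1+5}$, with Cartesian coordinates $(T,X,\dots)$. Let $\mathbb L$ be the linearization of \eqref{reduced} about it, acting on $Z=(\dot u,\dot y)$. Put
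$$X_0:=\Gamma^{1/5}=\sqrt{\log N},\qquad\beta(X):=\min\big(1,(X_0/|X|)^{3/2}\big).$$

\begin{lemma}\label{linear}
There is a weight $\Theta=V+O(X_0)$ on $\{-2\Gamma\le V\le0\}$ with the following property. Let $\Omega\subset\{V\le0\}$ be the past of a point, and let $Z$ be smooth on $\Omega$, with bounded support contained in $\{V\ge-2\Gamma\}$. Then $\|Z\|_{\mathcal S}\lesssim\Gamma\|\mathbb LZ\|_{\mathcal S'}$, where
\begin{align*}
\|Z\|_{\mathcal S}&:=\|e^{-\Theta}\beta^{1/2}(Z,\nabla Z)\|_{L^2(\Omega)}+\|e^{-\Theta}\langle X\rangle\dot y\|_{L^2(\Omega)},\\
\|H\|_{\mathcal S'}&:=\|e^{-\Theta}\beta^{-1/2}H\|_{L^2(\Omega)}.
\end{align*}
\end{lemma}

\begin{proof}
Extend $H=\mathbb LZ$ by zero. By finite speed of propagation we may replace $Z$ by the retarded solution on a region $\{V\le0,\ T\le T_1\}\supset\Omega$ with $T_1\ge0$. We foliate this region by the level sets of $\mathsf t:=V+\int_0^X\beta$. Note that $|\mathsf t-V|\le3X_0$. Put
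$$\mathsf e:=|\nabla Z|^2+\beta\dot u^2+\dot y\cdot(u^2+2+\MM_0)\dot y,$$
and let $E(\mathsf t)$ be the integral of $\mathsf e+2(1-\beta)Z_T\cdot Z_X$ over a level set, with respect to the space variables. Since $2+\MM_0\ge0$, this density is at least $\beta|\nabla Z|^2+\beta\dot u^2+u^2|\dot y|^2$.

By Proposition \ref{planar}(a), $u-X$ and its gradient are $O(e^V)$, and $y$ and its gradient are $O(e^{V-c|X|})$. Hence
\begin{multline*}
\partial_T\mathsf e-2\nabla_x\cdot(Z_T\cdot\nabla_xZ)=4\dot y\cdot\dot y_T+2\beta\dot u\dot u_T-2Z_T\cdot H\\
+O(e^V)\big(\langle X\rangle|\dot y|^2+|\dot y||\dot y_T|+e^{-c|X|}(|Z|^2+|\nabla Z|^2)\big).
\end{multline*}
The fluxes through $V=0$ and $T=T_1$ have a favourable sign.

Suppose first that $\mathsf t\le-5X_0$. Then $e^V\le e^{-2X_0}$, and the level set contains the full range $|X|\le X_0$. On any interval containing $[-X_0,X_0]$ we have
\begin{equation}\label{hardy}
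\int\beta^{-1}g^2\,dX\le(1+CX_0^{-4})\int(\beta g_X^2+X^2g^2)\,dX.
\end{equation}
To see this, let $\chi_0$ be a cutoff to $|X|\le X_0$ which equals $1$ for $|X|\le X_0/2$. Since $-\partial_X^2+X^2\ge1$,
$$\int\chi_0^2g^2\le\int\chi_0^2(g_X^2+X^2g^2)-\int\chi_0\chi_0''g^2.$$
Here $|\chi_0''|\lesssim X_0^{-4}X^2$, and $\beta^{-1}\le X^2$ wherever $\chi_0\ne1$. This gives \eqref{hardy}.

We combine \eqref{hardy} with the inequalities $4\dot y\cdot\dot y_T\le2\beta|\dot y_T|^2+2\beta^{-1}|\dot y|^2$ and $|u^2-X^2|\lesssim e^V\langle X\rangle$, and obtain
$$E'\le(2+CX_0^{-4})E+2\|\beta^{-1/2}H\|_{L^2}E^{1/2}.$$
For $\mathsf t\ge-5X_0$ we add $|\dot y|^2$ to $\mathsf e$. By \eqref{hardy} this changes $E(-5X_0)$ by a bounded factor. Pointwise estimates then give the same inequality with a constant $C$ in place of $2+CX_0^{-4}$.

Put $\Theta:=(1+CX_0^{-4})\mathsf t+C\max(\mathsf t+5X_0,0)$. This is $V+O(X_0)$, because $\Gamma X_0^{-4}=X_0$. The claim follows from Gronwall's inequality and Cauchy-Schwarz, as $\mathsf t$ ranges over an interval of length $O(\Gamma)$.
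\end{proof}

\section{Proof of the crossing proposition}\label{crossing-sec}

Extend $\rr$ to an $O(1)$-Lipschitz function on $S^4$ with the same range, let $\tilde\rr$ be its mollification at scale $h$, and put $s:=(t+\tilde\rr(\omega))/h$. By the \emph{layer} we mean the set $\{-C\Gamma h\le t+r\le0,\ \frac12\le r\le2\}$. If $P$, $P'$ lie in the layer and $P'$ is in the future of $P$, then \eqref{causal} gives $|\omega-\omega'|\lesssim(\Gamma h(t'-t))^{1/2}$, and so
\begin{equation}\label{monotone}
s(P')-s(P)\ge\frac{t'-t}{2h}-C\Gamma.
\end{equation}
Let $Y:=\Gamma^{C_1}$, where $C_1\ge30$ is a sufficiently large constant. The \emph{zone} is the part of the layer where $|s|\le7Y$. By \eqref{monotone}, two causally related points of the zone are within $O(Yh)$ of each other. Thus the problem in the zone is local.

\divider{Local frames.}

Replacing $\phi$ by $-\phi$ if necessary, we may assume that $LU>0$ on $\Sigma$. For $\omega\in B$, let $P_\omega$ be the point of $\Sigma$ above $\omega$. Let $X$ and $V$ be the affine functions which vanish at $P_\omega$ and have differentials
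$$dX=\frac{dU}{h\sqrt\sigma},\qquad dV=\frac{\kappa\,d(t+r)}h,\qquad\text{evaluated at }P_\omega.$$
By \eqref{kS} we have $\langle dX,dX\rangle=-\langle dX,dV\rangle=\sigma/h^2$ and $\langle dV,dV\rangle=0$. Thus $T:=V+X$ and $X$ belong to a system of Minkowski coordinates with unit of length $h/\sqrt\sigma$, obtained by a bounded Lorentz transformation. We call this the \emph{$\omega$-frame}, and rescale the fields to it, so that $\phi$ is divided by $\sqrt\sigma/h$. By convexity, $\Cone\subset\{V\le0\}$.

Let $f$, $f^+$, $p$, $y$ be given by Proposition \ref{planar} for the parameters at $\omega$. We apply Taylor's theorem to $U$, and Lemma \ref{laplace} with $\delta=O(\Gamma N^{0.22-0.25})$. Using $S=r^2\kappa\sqrt\sigma$ and \eqref{interp}, we find that in the $\omega$-frame, within distance $O(Y)$ of the origin,
\begin{equation}\label{frozen}
u^-=X+f(V)+\OO(N^{-c}),\qquad W^+=f^+(V)-f(V)+\OO(N^{-c}).
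\end{equation}
Here $W^+$ denotes the main term in \eqref{out}. The power of $\Gamma$ implicit in $\OO$ does not depend on $C_1$. In the same region, the functions $X$, $V$ of a second frame with $|\omega'-\omega|\lesssim Yh$ differ from those of the first by $O(N^{-c})$, as do their differentials.

\divider{The seed.}

Put $\vartheta(V):=\chi(V+\Gamma)e^V$, and define $y^s=(w,\,a\,dX+b\,dV)$ by
$$w:=\vartheta'\varphi,\qquad a:=\vartheta\varphi+(\vartheta'-\vartheta)\varphi'',\qquad a-b:=\vartheta'\varphi+(\vartheta''-\vartheta')\varphi'.$$
Then $y^s=0$ for $V\le-\Gamma$, and $y^s=y^0$ for $V\ge1-\Gamma$. Using $\varphi'=(1-X)\varphi$ one checks that
$$\Box w=X^2w-2(a-b),\qquad\partial^\alpha A_\alpha=\partial_X(a-b)-\partial_Va=-Xw.$$
These are the linearizations at $u=X$ of the scalar equation and of the gauge condition. So the current $\Jc^s$ needed to satisfy the linearized equation for $A$ is conserved. It is supported in $-\Gamma\le V\le1-\Gamma$, and has Gaussian decay in $X$. In two dimensions it can therefore be written as $\Jc^s=\dv G^s$, where $G^s$ is a multiple of $dT\wedge dX$, is supported in the same strip, and is $\OO(e^{-\Gamma-|X|})$.

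Let $G_\omega$ be the form $\eps(\omega)\chi(\Gamma-|X|)G^s$, defined using the $\omega$-frame. At the point $(t,r\omega)$, let $G^{(1)}$ be the average of the forms $G_{\omega'}$ against a mollifier of width $h$ centred at $\omega$. Then $G^{(1)}$ is supported within $O(\Gamma h)$ of $\Sigma$. In each $\omega$-frame, within distance $O(Y)$ of the origin, it is supported in $|V+\Gamma|\le2$ and
\begin{equation}\label{seed}
G^{(1)}=\eps(\omega)G^s+\OO(N^{-c}e^{-\Gamma}).
\end{equation}

\divider{The solution in the zone.}

We solve \eqref{reduced} with $\Jc=\dv G^{(1)}$, starting from $(u^-,0)$. Let $P$ be a point of the zone whose direction $\omega$ lies in $B$, and let $\Omega$ be its past. By \eqref{monotone}, only the part of $G^{(1)}$ within $O(Yh)$ of $P$ meets $\Omega$. In the $\omega$-frame we look for the solution on $\Omega$ in the form $(u^-,0)+\Psi+Z$, where
$$\Psi:=\chi(X+\Gamma)\big[\,\eps\,(0,y^s)+\chi(V+\Gamma)\,(p,\ y-\eps y^0)\,\big].$$
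The correction $Z$ is to be supported in $\Omega\cap\{V\ge-2\Gamma,\ T\ge-4\Gamma\}$, a set of diameter $O(Y)$.

By \eqref{frozen} and Proposition \ref{planar}(a), $(u^-,0)+\Psi$ differs from the planar solution by $\OO(N^{-c})$. It solves \eqref{reduced} up to an error $\OO(N^{-c}e^V)$. Indeed, since $u^-$ is a free wave, the error in \eqref{frozen} only appears multiplied by $\Psi$ or $\nabla\Psi$. The two cutoffs produce errors $\OO(e^{-c\Gamma}e^V)$, and the current is accounted for by \eqref{seed}. So the equation for $Z$ has the form
\begin{equation}\label{Z}
\mathbb LZ=\OO(N^{-c}e^V)+\OO(N^{-c})(Z,\nabla Z)+\mathcal Q(Z,\nabla Z),
\end{equation}
where $\mathcal Q$ consists of quadratic and cubic terms with coefficients $\OO(Y)$.

Put $\eta:=Y^{-4/5}$ and
$$\|Z\|_{\mathcal S,\eta}:=\sum_\alpha\frac{\eta^{|\alpha|}}{(|\alpha|!)^2}\sum_{|\alpha'|\le8}\eta^{|\alpha'|}\|\partial^{\alpha+\alpha'}Z\|_{\mathcal S},$$
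and define $\|\cdot\|_{\mathcal S',\eta}$ in the same way. In $\mathbb L$, the $l$-th derivatives ($l\ge1$) of the coefficient of $\dot y$ are $O(C^ll!\langle X\rangle)$. The other lower order coefficients obey such bounds with $e^{-c|X|}$ in place of $\langle X\rangle$. Also $\beta^{-1/2}\lesssim Y^{3/4}$. Hence, when we differentiate the equation and apply Lemma \ref{linear}, the commutators contribute $O(\Gamma\eta Y^{3/4})\|Z\|_{\mathcal S,\eta}$. This can be absorbed, first for finite partial sums, because $\Gamma Y^{-1/20}$ is small. We conclude that
$$\|Z\|_{\mathcal S,\eta}\lesssim\Gamma\|\mathbb LZ\|_{\mathcal S',\eta}.$$

The quantities $Y$, $\beta^{-1}$ and $e^{|\Theta-V|}$ are all $N^{o(1)}$, and $e^V\le1$. By the Leibniz rule and the embedding $H^4(\Omega)\subset L^\infty(\Omega)$, if $C_1$ is large then the right-hand side of \eqref{Z} has norm at most
$$N^{o(1)}\big(N^{-c}+N^{-c}\|Z\|_{\mathcal S,\eta}+\|Z\|_{\mathcal S,\eta}^2+\|Z\|_{\mathcal S,\eta}^3\big),$$
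with the corresponding bound for differences. The contraction mapping theorem gives a solution with $\|Z\|_{\mathcal S,\eta}\le N^{-c/2}$.

By uniqueness these local solutions agree with each other, and they agree with $(u^-,0)$ outside the future of the support of $G^{(1)}$. We thus have a smooth solution of \eqref{reduced}, and hence of \eqref{mkg}, on $\{s\le7Y\}$.

\divider{The fields $w$ and $A$ leave the cone.}

From now on $(u,y)$ denotes this solution. Let $P$ be a point of the zone with $s\ge Y$ and direction in $B$. In the corresponding frame we have $u(P)\sim Y$, and the current vanishes near $P$. Consider the algebra norms $|g|_{\eta'}:=\sum_\alpha\eta'^{|\alpha|}(|\alpha|!)^{-2}|\partial^\alpha g(P)|$. For $\eta/10\le\eta'\le\eta/2$, the bounds above give
$$|y|_{\eta'}+|\nabla u|_{\eta'}\lesssim1,\qquad|u^{-2}|_{\eta'}\lesssim Y^{-2}.$$
If $\eta''=(1-\Gamma^{-1})\eta'$, then $|\nabla^2y|_{\eta''}\lesssim\Gamma^4\eta^{-2}|y|_{\eta'}$. So \eqref{elliptic} yields
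$$|y|_{\eta''}\le C\Gamma^4(\eta Y)^{-2}|y|_{\eta'}\le e^{-2}|y|_{\eta'}.$$
After $\lfloor\Gamma\rfloor$ iterations we find that $y=\OO(e^{-\Gamma})$ for $Y\le s\le7Y$.

\divider{Erasing the residue.}

The following operations change nothing outside the future of the support of $G^{(1)}$. We first make a gauge transformation which rotates $\phi$ by the angle $-\chi(s/Y-1)\arctan(w/u)$. Then $\phi$ is real for $s\ge2Y$, and there \eqref{mkg} reads
$$\dv F=-\phi^2A,\qquad\Box\phi=A^\alpha A_\alpha\phi.$$
Let $\chi_-:=1-\chi(s/Y-3)$ and $I:=\dv(\chi_-F)$. On $\{2Y\le s\le6Y\}$ we solve
$$\Box\psi=I^\alpha I_\alpha\,\psi^{-3},\qquad\psi=\phi\ \text{ for }s\le\tfrac52Y.$$
The equation for $\psi-\phi$ has coefficients and source $\OO(e^{-\Gamma})$, and the source is supported in $s\ge3Y$. By \eqref{monotone} and a contraction in each past cone, using the energy estimate for $\Box$, it has a solution $\psi-\phi=\OO(e^{-\Gamma})$ supported in $s\ge3Y-C\Gamma$.

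Put $\tilde A:=-\psi^{-2}I$, with curvature $\tilde F$. The pair $(\psi,\tilde A)$ solves the scalar equation exactly: the real part is the equation for $\psi$, and the imaginary part is $\partial^\alpha I_\alpha=0$. Moreover
$$\dv\tilde F=-\psi^2\tilde A+\dv G^{(2)},\qquad G^{(2)}:=\tilde F-\chi_-F.$$
The form $G^{(2)}$ is $\OO(e^{-\Gamma})$, and is supported in $\frac52Y\le s\le4Y$. We replace $(\phi,A)$ by $(\psi,\tilde A)$ for $s\ge2Y$, and put $G:=G^{(1)}+G^{(2)}$. In the original units $G=\OO_h(e^{-\Gamma/2})$, as claimed.

\divider{The radiated wave.}

We return to the original units. For $4Y\le s\le6Y$ we have $A=0$, and $\Delta\psi:=\psi-u^-$ is a real free wave. By the form of $\Psi$, Proposition \ref{planar}(a) and \eqref{frozen},
\begin{equation}\label{match}
\Delta\psi=W^++\OO_h(N^{1/2-c})
\end{equation}
in this part of the zone. (For directions outside $B$, $\Delta\psi$ vanishes and $W^+$ is smaller than any power of $N$.) Let $\chi_+:=\chi(s/Y-4)$, and let $u^+$ be the retarded solution of $\Box u^+=[\Box,\chi_+]\Delta\psi$ on $\Cone$. By \eqref{monotone}, $u^+=\chi_+\Delta\psi$ for $s\le\frac{11}2Y$. So the solution continues as $(u^-+u^+,0)$, and it only remains to prove \eqref{out}.

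We claim that the retarded solution of $\Box v=H$ on $\Cone\cap\{t\ge-2\}$ obeys
\begin{equation}\label{kirchhoff}
h^2|H|+h^3|\nabla H|\le\mathbf 1_{\rm zone}+N^{-2}\quad\Longrightarrow\quad|v|\le\Gamma^C(h+|t|)^{-2}.
\end{equation}
Indeed, Kirchhoff's formula in five dimensions gives
$$|v(t,x)|\lesssim\int_{S^4}\int_0^{t+2}\big(d\,|H|+d^2|\nabla H|\big)(t-d,\,x+d\omega')\ \mathrm dd\,\mathrm d\omega'.$$
The term $N^{-2}$ contributes $O(1)$. By \eqref{monotone}, each of these null rays spends a time $O(Yh)$ in the zone. If a ray meets the zone at parameter $d$, then $|x+d\omega'|\ge|t|+d-Yh$. This forces $r\ge|t|-Yh$ and
$$rd\,|\omega-\omega'|^2=(r+d)^2-|x+d\omega'|^2\lesssim Yh.$$
Also $r+d\sim1$. Hence each dyadic range of $d\ge Yh$ contributes
$$\lesssim d^2h^{-3}\cdot Yh\cdot\min\big(1,(Yh/rd)^2\big)\lesssim Y^3(r+Yh)^{-2}\lesssim Y^3(h+|t|)^{-2}.$$
The range $d\le Yh$ contributes $O(Y^3)$. There are $O(\log N)$ ranges, and \eqref{kirchhoff} follows.

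Applying \eqref{kirchhoff} to the derivatives of $u^+$ gives $u^+=\OO_h(N^{1/2}(h+|t|)^{-2})$. By Lemma \ref{laplace} the same holds for $W^+$. Now let $\tilde\chi$ be a fixed cutoff which equals $1$ near $\partial\Cone$ and vanishes near $\{x=0,\ t\le-\frac12\}$, so that $\tilde\chi\chi_+$ is smooth. We apply \eqref{kirchhoff} to a multiple of $u^+-\tilde\chi\chi_+W^+$. In the zone its d'Alembertian is $[\Box,\chi_+](\Delta\psi-W^+)$, which is controlled by \eqref{match}. Elsewhere it is $\OO_h(e^{-c\Gamma})$, by Lemma \ref{laplace}. We obtain
$$|u^+-W^+|\le N^{1/2-c}(h+|t|)^{-2}\qquad\text{for }t\ge t_+,$$
and \eqref{out} follows from \eqref{interp}. This proves Proposition \ref{crossing}, and with it Theorem \ref{main}.

\end{document}
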